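\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}

\title{Low-temperature Glauber dynamics on the square orders in polynomial time from every initial state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Glauber dynamics for the low-temperature Ising model is a noisy majority vote. On an $L\times L$ square with free boundary, its mixing time is exponential in $L$. We prove that, at all sufficiently low positive temperatures, the passage between the two phases is the only slow mode. From every initial configuration, the law at time $L^C$ is exponentially close to a mixture of the plus and minus phases. In particular, a quench from independent fair spins reaches equilibrium in polynomial time. The main step shows that an interface can be translated at polynomial cost by sliding a single kink along it. Attractiveness then lets us avoid any analysis of how its shape relaxes. We also bound the relaxation time polynomially whenever the spins on one side of the square, and on an arbitrary further set, are frozen to plus.
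\end{abstract}

\section{Introduction}

\subsection{The model}

Let $Q$ be a finite rectangle in $\mathbb Z^2$. A \emph{wall} of a configuration $\sigma\in\{-1,+1\}^Q$ is a dual edge separating two neighboring sites of $Q$ with different spins. Write $|\sigma|$ for the number of walls. Fix an inverse temperature $\beta$, put $\kappa=e^{-2\beta}$, and let $\mu_Q(\sigma)$ be proportional to $\kappa^{|\sigma|}$. This is the Ising model with free boundary. In the Glauber dynamics, each site has a rate-one Poisson clock. When the clock rings, the site redraws its spin from $\mu_Q$ conditioned on all other spins. As $\beta\to\infty$ the update becomes a majority vote with fair tie-breaking, the model studied by Damron and Sen \cite{DS} on the $3$-regular tree.

The basic question about these dynamics is whether a disordered initial state orders, or gets trapped with both phases present. At $\beta=\infty$ traps exist on the square, since a configuration of wide parallel stripes never changes. We show that at large finite $\beta$ no trap lasts more than polynomial time, whatever the initial state.

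We will also freeze spins. For $W\subset Q$, let $\mu_Q^W$ be $\mu_Q$ conditioned on $\sigma\equiv+1$ on $W$. In the corresponding dynamics, the sites of $W$ are never updated. We write $P_t$ for the semigroup and
\[
\cE(g)=\sum_{x\in Q\setminus W}\mu_Q^W(\Var_x g)
\]
for the Dirichlet form, where $\Var_x$ is the variance given all spins except the one at $x$. The relaxation time $\trel(Q,W)$ is the least $s$ such that $\Var(g)\le s\,\cE(g)$ for all $g$.

Paths and clusters use nearest-neighbor adjacency, while $*$-clusters also allow diagonal steps. Distances and diameters are in $\ell^\infty$ unless stated otherwise. Throughout, $\beta\ge\beta_0$ for a large absolute constant $\beta_0$. The positive constants $C,c$ depend only on $\beta$ and may change from line to line.

\subsection{Main results}

Let $Q_L=\{1,\dots,L\}^2$ and $\mu=\mu_{Q_L}$. Let $\Omega_+$ be the set of configurations with no minus $*$-cluster of diameter at least $L/4$, and put $\Omega_-=-\Omega_+$. These sets are disjoint, and their union has probability at least $1-e^{-cL}$. The two \emph{phases} are the measures $\mu_\pm=\mu(\cdot\mid\Omega_\pm)$.

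\begin{thm}\label{thm:order}
There is $\beta_0<\infty$ such that the following holds for $\beta\ge\beta_0$ and all large $L$. For every initial configuration $\sigma$ on $Q_L$ there is $\alpha=\alpha(\sigma)\in[0,1]$ such that
\[
\big\|P_t(\sigma,\cdot)-\alpha\mu_+-(1-\alpha)\mu_-\big\|_{\TV}\le e^{-cL}\qquad\text{for all } L^C\le t\le e^{cL}.
\]
\end{thm}

Theorem~\ref{thm:order} comes from a Poincar\'e inequality for \emph{even} functions, meaning those with $g(-\sigma)=g(\sigma)$.

\begin{thm}\label{thm:even}
For $\beta\ge\beta_0$ and all large $L$, every even $g$ satisfies $\Var_\mu(g)\le L^C\cE(g)$.
\end{thm}

The smallest nonzero eigenvalue of minus the generator is exponentially small in $L$ \cite{Thomas,M94}. The next statement says that it is the only such eigenvalue, and that symmetric initial laws do not feel it.

\begin{cor}\label{cor:quench}
Let $\beta\ge\beta_0$ and let $L$ be large.
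\begin{enumerate}
\item Suppose the initial law is invariant under $\sigma\mapsto-\sigma$, as it is for independent fair spins. Then the law at any time $t\ge L^C$ is within $e^{-L}$ of $\mu$ in total variation.
\item If $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ are the eigenvalues of minus the generator, then $\lambda_2\ge L^{-C}$.
\end{enumerate}
\end{cor}

These results rest on the following bound, in which three sides of the square may remain free.

\begin{thm}\label{thm:pinned}
For $\beta\ge\beta_0$ and all large $L$, one has $\trel(Q_L,W)\le L^C$ for every $W\subset Q_L$ that contains a side of $Q_L$.
\end{thm}

Theorem~\ref{thm:pinned} is proved in Section~\ref{sec:pinned}, using the interface estimate of Section~\ref{sec:interface}. The other results are proved in Section~\ref{sec:free}.

\subsection{Relation to other work}

At zero temperature on $\mathbb Z^d$, $d\ge2$, independent spins with plus density $p$ fixate at $+1$ when $p$ is close to $1$ \cite{FSS}. The threshold is conjectured to be $1/2$, and it tends to $1/2$ as $d\to\infty$ \cite{Morris}. On trees, the threshold is studied in \cite{DS}, and its positive-temperature analogue in \cite{CM}. We do not settle the conjecture. Our results concern a finite square at positive temperature, and they do not say which phase a biased start selects.

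The closest earlier work is by Marcelli and Martinelli \cite{MM}, in exactly our setting. They showed that even functions relax much faster than general ones, so that every initial state first approaches one of the two phases. To our knowledge, no polynomial bound was known for this first stage, from either the worst or the uniformly random initial state. The physical picture goes back at least to \cite{SKR}: stripes are destroyed by thermally created kinks that diffuse along their boundaries.

Stronger bounds are known when the symmetry is broken in advance. With plus boundary conditions, the bound on the mixing time went from $\exp(L^{1/2+o(1)})$ \cite{M94} to $\exp(L^\varepsilon)$ \cite{MT} to $L^{O(\log L)}$ \cite{LMST}. A polynomial bound was recently proved by Ganguly and Gheissari \cite{GG}. The case of Theorem~\ref{thm:pinned} in which $W$ is the whole boundary is therefore not new, although we do not use it. On the torus, Gheissari and Sinclair \cite{GSi} proved fast mixing from the even mixture of the two constant states, and Gheissari and Sly \cite{GSl} proved rapid ordering from strongly biased independent spins. In all of these results the boundary condition or the initial state singles out a phase. A general initial state may contain any number of long interfaces, and no monotone comparison determines which phase wins.

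Several of our ingredients are standard. Recursion over overlapping rectangles is described in \cite{M99}. Lemma~\ref{lem:peierls}(d) is the local comparison argument of \cite{MO,GSi}. Lemma~\ref{lem:raise} is a canonical path argument in the sense of \cite{JS}. Comparing the dynamics with an equilibrium process in a larger domain is in the spirit of \cite{MT}. Two further observations drive the proof. First, it suffices to \emph{translate} an interface whose shape is already in equilibrium. Second, a crossing of either sign, which every configuration has, can be explored and then used as a frozen boundary.

\subsection{Attractiveness, Peierls estimates, and other tools}

We use attractiveness in its usual forms. Processes with ordered initial states and ordered boundary fields can be coupled so that they stay ordered. The measures $\mu_Q^W$ satisfy the FKG inequality and increase stochastically with $W$. In particular, $\mu_Q^W(\sigma_z=+1)\ge1/2$.

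The next three lemmas are proved in the appendix. The first is the cut-width bound of \cite{M94,BKMP}.

\begin{lem}\label{lem:cut}
On any subset $B$ of a square of side $r$, with any boundary condition, the relaxation time is at most $e^{Cr}$. Consequently, let $E_B$ denote conditional expectation given the spins outside $B$, in any of the Ising measures considered here. Then $\|g-E_Bg\|_2^2\le e^{Cr}\cE(g)$.
\end{lem}

Call a rectangle \emph{balanced} if the ratio of its sides is at most $10$. Call $W$ \emph{anchoring} if it contains a full row or column. Write $B_r(z)$ for the set of sites of $Q$ within distance $r$ of $z$.

\begin{lem}\label{lem:peierls}
Let $Q$ be balanced, let $W$ be anchoring, and let $z\in Q$ and $r\ge1$.
\begin{enumerate}
\item[(a)] $\mu_Q^W(z\text{ is in a minus cluster of diameter}\ge r)\le e^{-r}$.
\item[(b)] $0\le\mu_Q^{W\cup B_r(z)^c}(\sigma_z=+1)-\mu_Q^W(\sigma_z=+1)\le e^{-r}$.
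\item[(c)] Suppose that $W'$ is anchoring and agrees with $W$ within distance $r$ of a set $V$. Then the marginals of $\mu_Q^W$ and $\mu_Q^{W'}$ on $V$ are within $2|V|e^{-r}$ in total variation.
\item[(d)] Started from all plus, the dynamics is within $2|Q|e^{-r}$ of $\mu_Q^W$ at time $e^{Cr}$.
\end{enumerate}
\end{lem}

The last tool turns a sequence of auxiliary moves into a Poincar\'e inequality. For a Markov kernel $K$ that preserves $\mu_Q^W$, let $\cost(K)$ be the least $s$ such that $\|g-Kg\|_2\le s\,\cE(g)^{1/2}$ for all $g$. The product $KK'$ means $K$ followed by $K'$.

\begin{lem}\label{lem:cost}
The cost is convex, $\cost(KK')\le\cost(K)+\cost(K')$, and $\cost(P_T)\le\sqrt T$. If $\|K(\sigma,\cdot)-K(\sigma',\cdot)\|_{\TV}\le1-q$ for all $\sigma,\sigma'$, then
\begin{equation}\label{eq:doeblin}
\Var(g)\le(2\cost(K)/q)^2\,\cE(g)\quad\text{for all }g.
\end{equation}
Suppose instead that $W=\emptyset$, that $K$ commutes with the global flip, and that the total variation bound holds once $\eta$ is identified with $-\eta$. Then \eqref{eq:doeblin} holds for all even $g$.
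\end{lem}

\section{Moving an interface}\label{sec:interface}

In this section $Q=\{1,\dots,a\}\times\{1,\dots,b\}$, where $a\le b\le4a$ and $a$ is large. We put $m=\lceil20\log a\rceil$, so that $e^{-m}\le a^{-20}$ and $e^{Cm}$ is polynomial in $a$. We will show that a frozen plus side spreads across $Q$ in polynomial time.

\begin{prop}\label{prop:spread}
There is $T\le a^C$ such that, for every $W$ containing the bottom row of $Q$ and every initial configuration, the following hold at time $T$.
\begin{enumerate}
\item[(i)] With probability at least $1/100$, no minus path joins row $\lfloor b/2\rfloor$ to row $\lfloor3b/5\rfloor$.
\item[(ii)] With probability at least $1/(10b)$, there is a column such that, once its top $2m$ spins are set to $+1$, no minus path joins the left and right sides.
\end{enumerate}
\end{prop}

We compare the dynamics with one in a taller strip that contains a single interface. In that strip the height of the interface is nearly uniform in equilibrium, and we show that it also becomes nearly uniform under the dynamics.

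\subsection{Interfaces in a strip}

Let $\Lambda=\{1,\dots,a\}\times\{-b,\dots,b+1\}$. This is a balanced rectangle, and its left and right sides are free. Let $\nu$ be the Ising measure on $\Lambda$ with the bottom row frozen to $+1$ and the top row frozen to $-1$. Let $\pi$ be the measure with both end rows frozen to $+1$, and let $\zeta$ be the ratio of the partition function of $\nu$ to that of $\pi$. For $V\subset\Lambda$, write
\[
p(V)=\pi(\sigma\equiv+1\text{ on }V),\qquad \pi^V=\pi(\cdot\mid\sigma\equiv+1\text{ on }V).
\]

Suppose that $\xi$ has the boundary values of $\nu$ and that $V$ contains both sites adjacent to each wall of $\xi$. If $\sigma=\xi$ on $V$, then the walls of $\sigma$ are the disjoint union of those of $\xi$ and those of the product $\sigma\xi$. Hence
\begin{equation}\label{eq:weight}
\nu(\sigma=\xi\text{ on }V)=\kappa^{|\xi|}p(V)/\zeta,\qquad\text{and given this event, }\sigma\xi\text{ has law }\pi^V.
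\end{equation}

Orient every wall so that the plus spin is on its right. We trace walls by the following rule. At the head of the current wall, look at the two sites ahead. If the right one is minus, turn right. If the right one is plus and the left one is minus, go straight. If both are plus, turn left. Stop on reaching a side of $\Lambda$.

An \emph{interface} of $\sigma$ is a trail $\gamma=(e_1,\dots,e_N)$ traced in this way from the left side to the right side. Here a trail is a walk with distinct edges, and we write $v_0,\dots,v_N$ for its vertices. Under $\nu$, more walls leave the left side than arrive there, so every configuration has an interface. Distinct interfaces are edge-disjoint, and there are at most $2b+1$ of them.

Let $\sigma_\gamma$ be the configuration with the boundary values of $\nu$ whose walls are exactly the edges of $\gamma$. Let $\Delta_i$ consist of the two sites separated by $e_i$, together with the site ahead on the right if $\gamma$ turns left after $e_i$. Then $\Delta(\gamma)=\bigcup_i\Delta_i$ is the set of sites inspected while tracing $\gamma$. If $\gamma$ is an interface of $\sigma$, then $\sigma\sigma_\gamma$ is constant along $\Delta(\gamma)$ and equals $+1$ just below $e_1$. So the event that $\gamma$ is an interface is
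\[
E(\gamma)=\{\sigma=\sigma_\gamma\text{ on }\Delta(\gamma)\}.
\]
On this event, the plus sites of $\Delta(\gamma)$ form a connected set joining the two sides. We write $w(\gamma)=\nu(E(\gamma))$ and $\nu_\gamma=\nu(\cdot\mid E(\gamma))$. Both are described by \eqref{eq:weight}.

Call $\gamma$ \emph{regular} if
\begin{equation}\label{eq:regular}
N\le1.001\,a\qquad\text{and}\qquad\|v_i-v_k\|_1\ge|i-k|/2\quad\text{whenever }|i-k|\ge m.
\end{equation}
A regular interface has at least $a$ horizontal edges, so its vertical extent is at most $a/1000$.

\begin{lem}\label{lem:regular}
With $\nu$-probability $1-O(a^{-15})$, there is exactly one interface, and it is regular.
\end{lem}

\begin{proof}
Fix a trail with $\ell$ edges whose endpoints are at $\ell^1$-distance $d$. Close it up by a shortest dual path, and flip the sites enclosed an odd number of times. The end rows are not affected. If the trail consisted of walls, this injective map removes at least $\ell-d$ walls in total. So the trail consists of walls with probability at most $\kappa^{\ell-d}$.

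If the trail joins the two sides, we may instead close it with a horizontal line and with segments of the free sides, which carry no walls. This gives the bound $\kappa^{\ell-a}$. Two edge-disjoint trails joining the sides can be closed with each other, which gives the bound $\kappa^{\ell_1+\ell_2}$.

There are at most $Ca^23^\ell$ trails with $\ell$ edges. For large $\beta$, a union bound shows that the first condition in \eqref{eq:regular} fails, or two interfaces exist, with probability at most $e^{-ca}$. The second condition fails with probability at most $Ca^2\sum_{\ell\ge m}(3\sqrt\kappa)^\ell=O(a^{-18})$.
\end{proof}

Since there are $O(a)$ interfaces in any configuration, the events $E(\gamma)$ may be treated as disjoint at a total error of $O(a^{-14})$.

The \emph{level} of $\gamma$ is the integer $h$ such that its highest horizontal edge lies between rows $h$ and $h+1$. Let $\cI_h$ be the set of regular interfaces of level $h$, and put
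\[
I=[-b+a/100,\ b-2m]\cap\mathbb Z,\qquad\cI=\bigcup_{h\in I}\cI_h.
\]
Write $\tau$ for the upward shift by one unit. It maps $\cI_h$ bijectively onto $\cI_{h+1}$ when $h,h+1\in I$.

\subsection{The interface does not stick to the ends}

\begin{lem}\label{lem:ends}
With $\nu$-probability at least $0.93$, there is an interface in $\cI$.
\end{lem}

\begin{proof}
Let $\Lambda'$ consist of the lowest $\lfloor a/50\rfloor$ rows of $\Lambda$, and define $\nu',p',\zeta'$ for this shorter strip as above. A regular interface whose level lies below $I$ is also an interface of $\Lambda'$. By attractiveness, $p(\Delta(\gamma))\le p'(\Delta(\gamma))$. So by \eqref{eq:weight}, the total weight of these interfaces is at most $\zeta'/\zeta$ times the expected number of interfaces under $\nu'$. That expectation is $1+o(1)$, by the bound on two trails in the last proof. Also $\zeta'\le\sum_\gamma\kappa^{N}=o(1)$, where the sum is over the interfaces of $\Lambda'$.

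To bound $\zeta'/\zeta$, expand each edge weight as $\kappa+(1-\kappa)\mathbf 1_{\{\sigma_x=\sigma_y\}}$. This identifies $1-\zeta$ as the probability of an open path between the end rows, in the random-cluster measure with $q=2$ in which the two end rows are wired together.

The strip $\Lambda$ contains $40$ stacked copies of $\Lambda'$, and such a path crosses all of them. Wire the end rows of all the copies to those of $\Lambda$. This increases the random-cluster measure \cite[Chapter~4]{Grimmett} and makes the copies independent. Therefore
\[
1-\zeta\le(1-\zeta')^{40},\qquad\text{and so}\qquad\zeta'/\zeta\le(1+o(1))/40.
\]
The same argument applies to levels above $I$, using the highest $\lfloor a/50\rfloor$ rows. Lemma~\ref{lem:regular} completes the proof.
\end{proof}

\subsection{Raising the interface by one unit}

For a function $u$ of the spins in $\Lambda$, define
\[
M_h(u)=\sum_{\gamma\in\cI_h}w(\gamma)\,\nu_\gamma(u).
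\]
In the next lemma, $\cE$ is the Dirichlet form for $\nu$.

\begin{lem}\label{lem:raise}
If $0\le u\le1$ and $h,h+1\in I$, then
\[
|M_{h+1}(u)-M_h(u)|\le a^C\cE(u)^{1/2}+a^{-12}.
\]
\end{lem}

\begin{proof}
We first record two properties of $p$. Write $p(V)$ as a product of conditional probabilities, adding one site at a time. Each factor is at least $1/2$. By Lemma~\ref{lem:peierls}(b), each factor is within $e^{-m}$ of a number that depends only on the geometry within distance $m$ of that site. Hence, for $|V|\le4a$,
\begin{align}
p(\tau V)&=(1+O(a^{-19}))\,p(V)&&\text{if $V$ is at distance $>m+1$ from the end rows,}\label{eq:shift}\\
p(V\cup V')&\le2\,p(V)\,p(V')&&\text{if $V$ is at distance $>m$ from $V'$.}\label{eq:factor}
\end{align}
By \eqref{eq:weight} and \eqref{eq:shift}, $w(\tau\gamma)=(1+O(a^{-19}))w(\gamma)$ for $\gamma\in\cI_h$. It therefore suffices to show that
\begin{equation}\label{eq:toshow}
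\sum_{\gamma\in\cI_h}w(\gamma)\,|\nu_{\tau\gamma}(u)-\nu_\gamma(u)|\le a^C\cE(u)^{1/2}+O(a^{-15}).
\end{equation}

\medskip\noindent\textbf{Step 1: the intermediate states.}
The configurations $\sigma_\gamma$ and $\sigma_{\tau\gamma}$ differ exactly at the sites just above the horizontal edges of $\gamma$. We flip these sites in the order of the trail. For $0\le j\le N$, let $\xi_j$ be $\sigma_\gamma$ with the sites above the horizontal edges among $e_1,\dots,e_j$ flipped.

For $0<j<N$, let $f_j$ be the dual edge from $v_j$ to $\tau v_j$. This is the kink. The walls of $\xi_j$ are the sum modulo $2$ of
\[
\{\tau e_1,\dots,\tau e_j\},\qquad\{f_j\},\qquad\{e_{j+1},\dots,e_N\},
\]
where $f_j$ is absent if $j\in\{0,N\}$. In particular, $|\xi_j|\le N+1$.

Put $V_1=\bigcup_{i\le j}\Delta_i$ and $V_2=\bigcup_{i>j}\Delta_i$. Let $D_j$ be the union of $\tau V_1$, $V_2$, and the two sites separated by $f_j$. Define
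\[
E(\gamma,j)=\{\sigma=\xi_j\text{ on }D_j\},\qquad\nu_{\gamma,j}=\nu(\cdot\mid E(\gamma,j)).
\]
Formula \eqref{eq:weight} applies to this event. Also $\nu_{\gamma,0}=\nu_\gamma$ and $\nu_{\gamma,N}=\nu_{\tau\gamma}$.

\medskip\noindent\textbf{Step 2: they are not too unlikely.}
Let $V_1'=\bigcup_{i\le j-5m}\Delta_i$. By \eqref{eq:regular}, this set is at distance more than $m$ from $V_2$. It omits at most $15m$ sites of $V_1$. Using \eqref{eq:factor}, then the FKG inequality, then \eqref{eq:shift}, and then the FKG inequality again, we get
\[
p(\Delta(\gamma))\le2\,p(V_1')\,p(V_2)\le2^{15m+1}p(V_1)\,p(V_2)\le2^{15m+2}p(\tau V_1)\,p(V_2)\le2^{15m+4}p(D_j).
\]
Together with \eqref{eq:weight} and $|\xi_j|\le N+1$, this gives
\begin{equation}\label{eq:ratio}
w(\gamma)\le a^C\,\nu(E(\gamma,j)).
\end{equation}

\medskip\noindent\textbf{Step 3: they overlap little.}
We claim that for every $\sigma$,
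\begin{equation}\label{eq:overlap}
\#\{(\gamma,j):\gamma\in\cI_h,\ \sigma\in E(\gamma,j)\}\le a^C.
\end{equation}
Specify $j$, the edge $e_1$, and the edges $e_i$ with $|i-j|\le5m$. There are at most $a^C3^{10m}$ choices.

The configuration $\xi_j$ agrees with $\sigma_\gamma$ away from $e_1,\dots,e_j$, and with $\sigma_{\tau\gamma}$ away from $e_{j+1},\dots,e_N$. So by \eqref{eq:regular}, any $\sigma\in E(\gamma,j)$ agrees with $\sigma_\gamma$ on $\Delta_i$ for $i\ge j+5m$, and with $\sigma_{\tau\gamma}$ on $\tau\Delta_i$ for $i\le j-5m$. Tracing the walls of $\sigma$ from $\tau e_1$ and from $e_{j+5m}$ therefore recovers the rest of $\gamma$. This proves \eqref{eq:overlap}.

\medskip\noindent\textbf{Step 4: consecutive states differ locally.}
The pairs $(\xi_j,D_j)$ and $(\xi_{j+1},D_{j+1})$ differ only within distance $3$ of $v_j$. Let $B$ be the set of unfrozen sites of $\Lambda$ within distance $m+5$ of $v_j$. By \eqref{eq:weight} and Lemma~\ref{lem:peierls}(c), the marginals of $\nu_{\gamma,j}$ and $\nu_{\gamma,j+1}$ outside $B$ are within $O(a^{-18})$ of each other. The function $E_Bu$, computed under $\nu$, depends only on the spins outside $B$. Hence
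\[
|\nu_{\gamma,j+1}(u)-\nu_{\gamma,j}(u)|\le\nu_{\gamma,j}(G)+\nu_{\gamma,j+1}(G)+O(a^{-18}),\qquad G=\sum_B|u-E_Bu|,
\]
where the sum runs over all $O(a^2)$ boxes of this form. Lemma~\ref{lem:cut} gives $\nu(G)\le a^C\cE(u)^{1/2}$.

Now sum over $j$ and $\gamma$, and note that $\sum_\gamma w(\gamma)\le2$. By \eqref{eq:ratio} and \eqref{eq:overlap}, the left side of \eqref{eq:toshow} is at most
\[
a^C\sum_{\gamma,j}\nu\big(G\,\mathbf 1_{E(\gamma,j)}\big)+O(a^{-17})\le a^C\nu(G)+O(a^{-17}).
\]
This proves \eqref{eq:toshow}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:spread}}

Let $S$ be the event that there is an interface in $\cI$ of level at most $-2$. Lemma~\ref{lem:raise} with $u\equiv1$ shows that the numbers $M_h(1)$, $h\in I$, agree up to $O(a^{-11})$. At least $49$ percent of the levels in $I$ are at most $-2$. So Lemma~\ref{lem:ends} gives $\nu(S)\ge0.45$.

Let $Y$ be the dynamics for $\nu$, started from $\nu(\cdot\mid S)$. By reversibility, the law of $Y(T_1)$ has density $u/\nu(S)$ with respect to $\nu$, where $u=P_{T_1}\mathbf 1_S$. We have $0\le u\le1$, and the spectral theorem gives $\cE(u)\le1/T_1$. By Lemma~\ref{lem:ends},
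\[
\sum_{h\in I}M_h(u)\ge\nu(u)-0.07\ge0.38.
\]
Take $T_1=a^C$ with $C$ large. Then Lemma~\ref{lem:raise} shows that the numbers $M_h(u)$ agree up to $O(a^{-11})$. Since $|I|\le2b$,
\begin{equation}\label{eq:flat}
M_h(u)\ge\frac1{6b}\quad\text{for all }h\in I.
\end{equation}
Up to an error $O(a^{-14})$, the probability that $Y(T_1)$ has a regular interface with level in a given set $H\subset I$ is at least $\sum_{h\in H}M_h(u)$.

Next we compare $Y$ with the process $X$ on $Q$ in the proposition. The bottom row of $Q$ is frozen to plus, its top side is free, and the row above it in $\Lambda$ is frozen to minus. So if $X$ dominates, on $Q$, a process on $\Lambda$ whose top row is frozen to minus, it can be coupled to do so at all later times.

Apply this first to the process on $\Lambda$ that starts from all minus and has both end rows frozen to minus. Its equilibrium $\bar\pi$ is the flip of $\pi$. By Lemma~\ref{lem:peierls}(d) with signs reversed, its law at some time $T_0\le a^C$ is within $O(a^{-18})$ of $\bar\pi$.

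If $\gamma$ has level at most $-2$, then $\sigma_\gamma\equiv-1$ on $Q$. By \eqref{eq:weight}, the marginal of $\nu_\gamma$ on $Q$ is then the flip of the marginal of $\pi^{\Delta(\gamma)}$, so it is dominated by that of $\bar\pi$. The law of $Y(0)$ is within $O(a^{-14})$ of a mixture of such $\nu_\gamma$. Thus we can arrange that $X(T_0)\ge Y(0)$ on $Q$ outside an event of probability $O(a^{-14})$. Off that event, with $T=T_0+T_1$,
\[
X(T)\ge Y(T_1)\quad\text{on }Q.
\]
The events in (i) and (ii) are increasing, so it remains to check them for $Y(T_1)$.

For (i), use the levels with $\lfloor b/2\rfloor+a/1000+1\le h\le\lfloor3b/5\rfloor-2$. There are at least $0.09b$ of them. At each such level, the plus sites of $\Delta(\gamma)$ separate the two rows in question. By \eqref{eq:flat}, the probability in (i) is at least $0.015-o(1)$.

For (ii), use the level $h=b-2m$. By \eqref{eq:weight} and Lemma~\ref{lem:peierls}(a), under $\nu_\gamma$ the configuration $\sigma\sigma_\gamma$ has a minus cluster of diameter $a-1$ or more with probability at most $e^{-ca}$. Since $u\le1$, we may discard this possibility.

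Choose the column that contains a highest horizontal edge of $\gamma$. The sites of $Q$ above this edge are the top $2m$ sites of the column. A minus path crosses no edge of $\gamma$, so $\sigma_\gamma$ is constant along it. If the path joins the two sides, this constant must be $-1$, because we discarded long minus clusters of $\sigma\sigma_\gamma$.

On the other hand, the site under the chosen edge is joined to the bottom of $\Lambda$ by a path on which $\sigma_\gamma=+1$. Indeed, follow the plus sites of $\Delta(\gamma)$ to the first column, and then go down. So every minus path in $Q$ that joins the two sides uses one of the chosen $2m$ sites. Now (ii) follows from \eqref{eq:flat}. \qed

\section{Frozen sides: proof of Theorem~\ref{thm:pinned}}\label{sec:pinned}

\subsection{Exploring from a line}

Fix a balanced rectangle $Q$ and a set $W\subset Q$, possibly empty. For a row or column $\ell$, let $\cK_\ell(\sigma)$ be the union of the minus clusters that meet $\ell$. Let $F_\ell$ consist of $\ell$, $\cK_\ell$, and all neighbors of $\cK_\ell$.

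The value of $\cK_\ell$ determines the spins on $F_\ell$ and is determined by them. Every site of $F_\ell$ with a neighbor outside $F_\ell$ is plus. So under $\mu_Q^W$, given $\cK_\ell$, the spins outside $F_\ell$ are distributed as under $\mu_Q^{W\cup F_\ell}$. Let $R_\ell$ be the kernel that resamples them from this law. It is the conditional expectation given $\cK_\ell$, so it preserves $\mu_Q^W$. Applying the Poincar\'e inequality separately for each value of $\cK_\ell$ gives
\begin{equation}\label{eq:Rcost}
\cost(R_\ell)^2\le\max\{\trel(Q,W'):W'\supset W\cup\ell\}.
\end{equation}

In the next two lemmas, $o(1)$ refers to the limit of large rectangles and is uniform in $W$ and $\sigma$.

\begin{lem}\label{lem:glue}
Let $n$ be the longer side of $Q$. Suppose that $\ell\cup\cK_\ell(\sigma)$ is at distance at least $n/20$ from another row or column $\ell'$. Then $(R_\ell R_{\ell'})(\sigma,\cdot)$ is within $o(1)$ of $\mu_Q^{W\cup\ell}R_{\ell'}$ in total variation. If $W$ is anchoring, both measures are within $o(1)$ of $\mu_Q^W$.
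\end{lem}

\begin{proof}
Let $V$ be the set of sites within distance $n/50$ of $\ell'$. After $R_\ell$, the spins on $V$ are distributed as under $\mu_Q^{W\cup F_\ell}$. By Lemma~\ref{lem:peierls}(c), this marginal is within $o(1)$ of that of $\mu_Q^{W\cup\ell}$, and also of that of $\mu_Q^W$ if $W$ is anchoring.

By Lemma~\ref{lem:peierls}(a), under each of these measures, $F_{\ell'}$ lies inside $V$ with probability $1-o(1)$. So the resulting laws of $\cK_{\ell'}$ are within $o(1)$ of one another. The output of $R_{\ell'}$ depends only on $\cK_{\ell'}$, and $R_{\ell'}$ preserves $\mu_Q^W$.
\end{proof}

In the square $Q_L$, denote the four sides by $\mathsf l,\mathsf r,\mathsf t,\mathsf b$, and put
\[
J=R_{\mathsf l}R_{\mathsf r}R_{\mathsf l},\qquad\rho=\mu_{Q_L}^{W\cup\mathsf r}R_{\mathsf l}.
\]

\begin{lem}\label{lem:J}
Suppose that no minus path of $\sigma$ joins $\mathsf l$ to $\mathsf r$. Then after $R_{\mathsf l}R_{\mathsf r}$, with probability $1-o(1)$, all minus clusters have diameter less than $L/2$. Moreover, $\|J(\sigma,\cdot)-\rho\|_{\TV}=o(1)$. If $W$ is anchoring, then also $\|\rho-\mu_{Q_L}^W\|_{\TV}=o(1)$.
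\end{lem}

\begin{proof}
After $R_{\mathsf l}$, each minus cluster either lies in $\cK_{\mathsf l}$ or is disjoint from $F_{\mathsf l}$. By Lemma~\ref{lem:peierls}(a), with probability $1-o(1)$ all clusters of the second kind have diameter less than $L/2$. Since $\cK_{\mathsf l}$ misses $\mathsf r$, these include all clusters that meet $\mathsf r$. The same reasoning applied to $R_{\mathsf r}$ gives the first claim. The others follow from Lemma~\ref{lem:glue} with $\ell=\mathsf r$ and $\ell'=\mathsf l$.
\end{proof}

\subsection{Two adjacent frozen sides}

Let $\Theta(n)$ be the maximum of $\trel(Q,W)$ over all rectangles $Q$ with at most $n$ sites and side ratio at most $4$, and all $W$ that contain one horizontal side and one vertical side of $Q$.

\begin{prop}\label{prop:corner}
For $n\ge2$, one has $\Theta(n)\le n^C$.
\end{prop}

\begin{proof}
Take such a pair $(Q,W)$ with $Q$ large. By symmetry, we may assume that $Q$ has width $a$ and height $b\ge a$, and that $W$ contains the bottom row. Let $\ell$ be row $\lfloor3b/5\rfloor$ and let $\ell'$ be row $\lfloor2b/5\rfloor$. With $T$ from Proposition~\ref{prop:spread}, consider
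\[
K=P_TR_\ell R_{\ell'}.
\]
On the event in Proposition~\ref{prop:spread}(i), the set $\cK_\ell$ lies above row $\lfloor b/2\rfloor$, so Lemma~\ref{lem:glue} applies. Thus, for every $\sigma$, the measure $K(\sigma,\cdot)$ is at least $1/100$ times a probability measure within $o(1)$ of $\mu_Q^W$. Lemma~\ref{lem:cost} therefore applies with $q=1/200$.

When $\ell$ or $\ell'$ is frozen, the dynamics splits into independent processes on the two rectangles that have this row as a side. Each of these rectangles has at most $0.7n$ sites and side ratio at most $4$, and each has a frozen horizontal side and a frozen vertical side. By \eqref{eq:Rcost},
\[
\cost(K)\le\sqrt T+2\sqrt{\Theta(0.7n)}.
\]
There are only finitely many small rectangles. So for all large $n$,
\[
\Theta(n)\le C_1\Theta(0.7n)+n^{C_2},
\]
with $C_1,C_2$ independent of $n$. Iterating $O(\log n)$ times gives the result.
\end{proof}

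\subsection{One frozen side}

\begin{proof}[Proof of Theorem~\ref{thm:pinned}]
We may assume that $W\supset\mathsf b$. Apply Proposition~\ref{prop:spread} with $a=b=L$. Let $U$ be the kernel that picks a uniformly random column and resamples the unfrozen spins among its top $2m$ sites, conditionally on all other spins. By Lemma~\ref{lem:cut}, $\cost(U)\le L^C$. For any given column, $U$ turns those $2m$ spins to plus with probability at least $L^{-1}e^{-Cm}$.

By Proposition~\ref{prop:spread}(ii), from any initial state, after $P_TU$ there is probability at least $L^{-C}$ that no minus path joins $\mathsf l$ to $\mathsf r$. Given any such configuration, Lemma~\ref{lem:J} shows that $J$ produces a law within $o(1)$ of $\mu_{Q_L}^W$. Hence $K=P_TUJ$ satisfies the hypothesis of Lemma~\ref{lem:cost} with $q\ge L^{-C}$.

Each of $W\cup\mathsf l$ and $W\cup\mathsf r$ contains two adjacent sides. So \eqref{eq:Rcost} and Proposition~\ref{prop:corner} give $\cost(J)\le L^C$, and Lemma~\ref{lem:cost} completes the proof.
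\end{proof}

\section{Free boundary: proofs of Theorems~\ref{thm:order} and \ref{thm:even}}\label{sec:free}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Take $W=\emptyset$, and put
\[
K_+=\tfrac12J+\tfrac12R_{\mathsf t}R_{\mathsf b}J.
\]
Let $K_-$ be the same kernel with the roles of the two signs exchanged, and let $K=(K_++K_-)/2$. Then $K$ preserves $\mu$ and commutes with the global flip. By \eqref{eq:Rcost} and Theorem~\ref{thm:pinned}, $\cost(K)\le L^C$.

Fix $\sigma$. If no minus path joins $\mathsf l$ to $\mathsf r$, then $J(\sigma,\cdot)$ is within $o(1)$ of $\rho$, by Lemma~\ref{lem:J}. Otherwise, by planarity, no minus path of $-\sigma$ joins $\mathsf t$ to $\mathsf b$. In that case the rotated form of Lemma~\ref{lem:J} shows that $R_{\mathsf t}R_{\mathsf b}$ takes $-\sigma$, with probability $1-o(1)$, to a configuration with no minus path from $\mathsf l$ to $\mathsf r$. So $(R_{\mathsf t}R_{\mathsf b}J)(-\sigma,\cdot)$ is within $o(1)$ of $\rho$.

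In both cases, $K(\sigma,\cdot)$ is at least $1/4$ times a probability measure within $o(1)$ of either $\rho$ or its flip. The last part of Lemma~\ref{lem:cost} applies with $q=1/5$.
\end{proof}

The pair $\{\sigma(t),-\sigma(t)\}$ is itself a reversible Markov chain, and Theorem~\ref{thm:even} bounds its relaxation time. Every configuration has $\mu$-probability at least $e^{-CL^2}$. The standard spectral estimate \cite[Chapter~12]{LP} therefore gives $T\le L^C$ such that
\begin{equation}\label{eq:folded}
|P_t(\sigma,\eta)+P_t(\sigma,-\eta)-2\mu(\eta)|\le e^{-L}\mu(\eta)\qquad\text{for all }\sigma,\eta\text{ and }t\ge T.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $\Omega_0$ be the complement of $\Omega_+\cup\Omega_-$. A configuration in $\Omega_0$ has large $*$-clusters of both signs, so it has a connected component of walls with at least $L/100$ edges. Any component of walls can be erased by flipping spins. So Peierls' argument gives $\mu(\Omega_0)\le e^{-cL}$.

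A configuration in $\Omega_+$ has a plus path joining opposite sides. After one flip, a piece of this path with diameter at least $L/4$ remains. Hence the dynamics can pass between $\Omega_+$ and $\Omega_-$ only through $\Omega_0$.

By \eqref{eq:folded}, the law of $\sigma(T)$ is at most $3\mu$. The stationary process visits $\Omega_0$ during a time interval of length $t$ with probability at most $(1+tL^2)\mu(\Omega_0)$. So there is $c'>0$ such that, with probability at least $1-e^{-c'L}$, the process stays in one of the sets $\Omega_\pm$ throughout $[T,e^{c'L}]$.

Let $\alpha=P_T(\sigma,\Omega_+)$. For $2T\le t\le e^{c'L}$, define
\[
\phi(\eta)=\mathbb P\big(\sigma(T)\in\Omega_+,\ \sigma(t)=\eta\big).
\]
By the Markov property and \eqref{eq:folded}, we have $|\phi(\eta)+\phi(-\eta)-2\alpha\mu(\eta)|\le e^{-L}\mu(\eta)$. Also, $\phi$ has mass at most $e^{-c'L}$ outside $\Omega_+$, and $2\mu(\Omega_+)=1-\mu(\Omega_0)$. It follows that $\sum_\eta|\phi(\eta)-\alpha\mu_+(\eta)|\le e^{-cL}$. The same argument applies to $\Omega_-$. Adding the two estimates proves the theorem.
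\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quench}]
A flip-invariant initial law stays flip-invariant, so item 1 follows from \eqref{eq:folded}.

For item 2, choose a basis of eigenfunctions, each of which is even or odd. By Theorem~\ref{thm:even}, the nonconstant even ones have eigenvalue at least $L^{-C}$. Take two independent odd ones, with eigenvalues $\lambda\le\lambda'$. Some nonzero combination $g$ of them has $\mu_+(g)=0$, and hence also $\mu_-(g)=0$. With $s=L^C$, Theorem~\ref{thm:order} gives
\[
\|P_{2s}g\|_\infty\le\|P_sg\|_\infty\le2e^{-cL}\|g\|_\infty.
\]
Since $(P_s-e^{-\lambda s})(P_s-e^{-\lambda's})g=0$, we obtain $e^{-2\lambda's}\le6e^{-cL}$. So $\lambda'\ge1/s$ for large $L$, and at most one odd eigenvalue is smaller than $1/s$.
\end{proof}

\section{Open problems}

\begin{enumerate}
\item Does Theorem~\ref{thm:order} hold at all temperatures below the critical one?
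\item What is the correct exponent? Our constant $C$ is large and grows with $\beta$. The diffusion of a flat interface suggests that the worst initial state needs time of order $L^3$ \cite{SKR}.
\item Does the theorem hold on the torus? There a configuration may have tortuous winding interfaces, and there is no side from which to explore.
\item For independent initial spins with plus density $p>1/2$, does $\alpha(\sigma)$ tend to $1$ in probability? This is the finite-volume, positive-temperature form of the conjecture that the consensus threshold equals $1/2$.
\end{enumerate}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Let $\varrho$ be the Ising measure on $B$ with the given boundary condition. Join $\sigma$ to $\sigma'$ by changing spins in lexicographic order. At a given step, let $\eta$ be the current configuration. Let $\eta'$ be the complementary one, which equals $\sigma$ on the sites already treated and $\sigma'$ on the others.

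The step and the pair $(\eta,\eta')$ determine $(\sigma,\sigma')$. At most $r+1$ edges join treated to untreated sites, so $\varrho(\sigma)\varrho(\sigma')\le e^{Cr}\varrho(\eta)\varrho(\eta')$. Flip rates are bounded below, and the paths have length at most $r^2$. The canonical path bound \cite[Chapter~13]{LP} gives the first claim. The second follows by conditioning on the spins outside $B$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:peierls}]
(a) The event is decreasing, so we may assume that $W$ is a single row or column. Remove the minus $*$-cluster of $z$ from $Q$, and let $A$ be the component of the remaining set that contains $W$. The edge boundary of $A$ consists of walls. It is connected in the dual lattice, since $A$ is connected and $Q\setminus A$ is $*$-connected.

Suppose this boundary has $k$ edges. Since $Q$ is balanced and $A$ contains a full row or column, $Q\setminus A$ has diameter at most $20k$. Flipping $Q\setminus A$ shows that a given boundary occurs with probability at most $\kappa^k$. For an absolute constant $C_0$, there are at most $C_0^k$ possible boundaries with $k$ edges. Summing over $k\ge r/20$ proves (a) when $\beta_0$ is large.

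(b) The first inequality is attractiveness. For the second, explore the minus clusters that meet $B_r(z)^c$. By (a), they contain $z$ with probability at most $e^{-r}$. If they do not, then $z$ is either known to be plus or lies in a subset of $B_r(z)$ with plus boundary. In both cases its conditional probability of being plus is at least $\mu_Q^{W\cup B_r(z)^c}(\sigma_z=+1)$.

(c) Both measures are dominated by $\mu_Q^{W\cup W'}$. By (b), their one-site marginals on $V$ are within $e^{-r}$ of those of $\mu_Q^{W\cup W'}$. Use monotone couplings and a union bound.

(d) Fix $z$. The process started from all plus is dominated by the one in which $B_r(z)^c$ is also frozen. By Lemma~\ref{lem:cut}, the latter is within $e^{-r}$ of its equilibrium at time $e^{Cr}$. By (b), the probability of a plus at $z$ at that time is therefore at most $\mu_Q^W(\sigma_z=+1)+2e^{-r}$. Couple the process monotonically with a stationary copy, and sum over $z$.
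\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Convexity is the triangle inequality. Subadditivity follows from
\[
g-KK'g=(g-Kg)+K(g-K'g),
\]
since $K$ is a contraction in $L^2$. The bound for $P_T$ follows from the spectral theorem and the inequality $(1-e^{-x})^2\le x$ for $x\ge0$.

The total variation hypothesis says that $K$ contracts the oscillation $\max g-\min g$ by the factor $1-q$. The adjoint $K^*$ is a Markov kernel, so $K^*K$ contracts it by the same factor. Thus the self-adjoint operator $K^*K$ has norm at most $1-q$ on functions of mean zero. For such functions $\|Kg\|_2\le(1-q/2)\|g\|_2$, and so
\[
\|g\|_2\le\frac2q\|g-Kg\|_2\le\frac2q\cost(K)\,\cE(g)^{1/2}.
\]
In the flip-invariant case, $K$ and $K^*$ preserve the space of even functions, and the same argument applies on that space.
\end{proof}

\end{document}
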